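\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\bbS}{{\mathbb S}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}

\begin{document}

\title[Diameter Growth and Busemann Functions]{Diameter Growth and Busemann Functions\\ Under Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast geodesic spheres can spread in a one-ended manifold with nonnegative Ricci curvature and linear volume growth. Their diameter $D(r)$ obeys $\int^\infty (\log_+ D(r)/\log r)^2\,dr/r<\infty$ and $\log_+ D(r)=o(\sqrt{\log r})$. The integral condition is optimal in every dimension $n\ge3$. It follows that such manifolds have finite topological type if their sectional curvature is bounded below. The method behind the examples also gives a complete metric of nonnegative Ricci curvature on $\R^3$ whose Busemann function is not proper.
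\end{abstract}

\maketitle

\section{Introduction}

We consider complete, connected, noncompact Riemannian manifolds $M^n$ with $\Ric\ge0$. Fix $o\in M$ and write $|x|=d(o,x)$,
\[
S_r=\{x:|x|=r\},\qquad V(r)=\vol B(o,r),\qquad D(r)=\diam S_r,
\]
where the diameter is measured with the distance of $M$.

By a theorem of Calabi and Yau \cite{yau}, $V(r)\ge cr$ for $r\ge1$. One says that $M$ has \emph{linear volume growth} if also $V(r)\le Cr$. If $M$ has more than one end, it is the product of $\R$ with a compact manifold \cite{cg1}, so only the one-ended case is of interest.

Under linear volume growth the spheres have bounded area, but they can still become long and thin. Our first theorem says that this can only happen extremely slowly.

\begin{theorem}\label{T:upper}
If $M$ has $\Ric\ge0$, linear volume growth, and one end, then
\begin{equation}\label{E:main}
\int_e^\infty\Bigl(\frac{\log_+D(r)}{\log r}\Bigr)^2\,\frac{dr}{r}<\infty
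\qquad\text{and}\qquad \log_+D(r)=o\bigl(\sqrt{\log r}\,\bigr).
\end{equation}
In particular, $D(r)=O(r^\varepsilon)$ for every $\varepsilon>0$.
\end{theorem}

This problem was taken up by Sormani \cite{so1,so2}. She proved that the diameter growth is $o(r)$ and gave examples in which it is logarithmic. To our knowledge, the gap between these two rates has not been narrowed since. The next theorem shows that neither is the true one, and that \eqref{E:main} is.

\begin{theorem}\label{T:sharp}
Let $\phi:[0,\infty)\to[0,\infty)$ be concave and nondecreasing, with $\int_1^\infty\phi(s)^2s^{-2}\,ds<\infty$. There is a complete metric on $\R^3$ with $\Ric>0$, linear volume growth, and $\log D(r)\ge\phi(\log r)$ for all large $r$.
\end{theorem}

Products with $\bbS^{n-3}$ give examples with $\Ric\ge0$ in all higher dimensions. Thus, for concave $\phi$ and $n\ge3$, the rate $\exp\phi(\log r)$ can be reached if and only if $\int_1^\infty\phi^2s^{-2}\,ds$ converges. For instance, $D(r)$ may exceed $\exp(\sqrt{\log r}/\log\log r)$, and hence every power of $\log r$.

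Abresch and Gromoll \cite{ag} showed that a manifold with $\Ric\ge0$, sectional curvature bounded below, and diameter growth $o(r^{1/n})$ has finite topological type. The bound $o(r)$ is too weak for their theorem, while \eqref{E:main} is more than enough.

\begin{theorem}\label{T:type}
A manifold with $\Ric\ge0$, linear volume growth, and sectional curvature bounded below has finite topological type.
\end{theorem}

This was known under the further assumption that the volumes of unit balls are bounded away from zero \cite{sw}.

Diameter growth is closely tied to the Busemann function at $o$,
\[
b_o(x)=\lim_{R\to\infty}\bigl[R-d(x,S_R)\bigr].
\]
It dominates the Busemann function of every ray from $o$. When the sectional curvature is nonnegative, $b_o$ is proper and bounded below; this is the starting point of the soul theorem \cite{cg2}. Whether $\Ric\ge0$ suffices for properness was a long-standing question. It does suffice under Euclidean volume growth \cite{shen} and under linear volume growth \cite{so1}. Pan and Wei \cite{pw} found counterexamples in dimensions $n\ge4$, as universal covers of doubly warped products. In dimension two, $\Ric\ge0$ is a sectional curvature bound. As far as we know, dimension three has remained open.

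\begin{theorem}\label{T:bus}
For each $n\ge3$ there is a complete metric on $\R^n$ with $\Ric\ge0$ for which $b_o$ is not proper: $b_o(p_j)\to-\infty$ along a sequence $p_j$, and $\{b_o=0\}$ is not compact. Given any function $\omega(r)\to\infty$, one can also arrange that $V(r)\ge r^n/\omega(r)$ for all large $r$.
\end{theorem}

The last statement shows that the volume hypothesis in Shen's theorem \cite{shen} cannot be relaxed.

The idea behind these results comes from the work of Damanik and Killip \cite{dk} on half-line Schr\"odinger operators. If neither $q$ nor $-q$ produces a bound state, there are positive solutions of $u''=qu$ and $v''=-qv$. They observed that the functions
\[
\Gamma_{\rm e}=\tfrac12\bigl(\log(u/v)\bigr)',\qquad \Gamma_{\rm o}=-\tfrac12\bigl(\log(uv)\bigr)'
\]
satisfy $\Gamma_{\rm o}'=\Gamma_{\rm o}^2+\Gamma_{\rm e}^2$ and $\Gamma_{\rm o}\le0$. Multiplying by $t$ and integrating bounds $\int t\,\Gamma_{\rm e}^2$, and then the Cauchy--Schwarz inequality bounds $\int|\Gamma_{\rm e}|$; see \cite[Lemma~6.4]{dk}.

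The same equations say that the metric $dt^2+u^2dx^2+v^2dy^2$ has $\Ric(\partial_t,\partial_t)=0$. In this reading, $uv$ is the area of a cross-section and $\Gamma_{\rm e}$ is its shear. The argument gives
\[
\int_1^r t\,\Gamma_{\rm e}(t)^2\,dt\le C+\tfrac12\log\bigl(u(r)v(r)\bigr),
\]
so bounded area forces $\log(u/v)=o(\sqrt{\log r})$. This is the model for Theorem~\ref{T:upper}. Conversely, one may prescribe the shear freely, subject to such a bound, and solve for the area. This is the source of Theorems~\ref{T:sharp} and~\ref{T:bus}.

On a general manifold the cut locus prevents us from arguing ray by ray. In Section~\ref{S:2} we therefore replace the distance by a harmonic function $h$, and the shear by its Hessian. Section~\ref{S:3} contains two facts about volumes of balls. The first is that, along the flow of $\nabla h$, the logarithm of the volume of a ball of fixed radius varies by at most a multiple of $\int|\nabla^2h|$. The second is that stretching a cross-section makes such balls lose volume. Theorems~\ref{T:upper} and~\ref{T:type} are deduced in Section~\ref{S:4}. Sections~\ref{S:5} and~\ref{S:6} contain the constructions.

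Controlling a gradient flow through an integral bound on the Hessian is a technique of Cheeger--Colding \cite{cc}, Colding--Naber \cite{cn1}, and Kapovitch--Wilking \cite{kw}. Differentiating a two-point kernel along a vector field in both variables, as in Lemma~\ref{L:transport}, is familiar from Bru\`e--Semola \cite{bs}. The slow deformation of cones in Lemma~\ref{L:link} is a version of a construction of Colding--Naber \cite{cn2}.

\section{Estimates for a Harmonic Function}\label{S:2}

In Sections~\ref{S:2}--\ref{S:4}, $M$ satisfies the hypotheses of Theorem~\ref{T:upper}. The positive constants $c$ and $C$ may depend on $(M,o)$, while $C_n$ depends only on the dimension. We write $A(r,r')=\{r\le|x|\le r'\}$.

Fix a ray $\gamma$ from $o$ and let $b(x)=\lim_{t\to\infty}[t-d(x,\gamma(t))]$. This function is subharmonic \cite{cg1}. We will use Sormani's theorem \cite{so1,so2}: under linear volume growth, the level sets of $b$ are compact and $\diam\{b=t\}=o(t)$ as $t\to\infty$.

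\begin{lemma}\label{L:basic}
{\rm(a)} $D(r)=o(r)$.

{\rm(b)} $D$ is upper semicontinuous, and $D(r')\le D(r)+2(r'-r)$ for $r'\ge r$.

{\rm(c)} For large $r$ and all $x\in S_r$,
\[
cD(r)\le\vol B(x,D(r))\le CD(r).
\]
\end{lemma}

\begin{proof}
(a) The compact set $\{b=t\}$ separates $\{b<t\}$ from the unbounded set $\{b>t\}$. As $M$ has one end, $\{b<t\}$ is bounded. Hence $b\to\infty$ at infinity. If $x\in S_r$ and $t=b(x)$, then $d(x,\gamma(t))=o(t)$. So $r=t+o(t)$ and $d(x,\gamma(r))=o(r)$, uniformly in $x$.

(b) Semicontinuity follows from compactness of balls. The inequality holds because every point of $S_{r'}$ is within $r'-r$ of $S_r$.

(c) Write $V(r)=\int_0^r\alpha$. By Bishop--Gromov, $\alpha(r)/r^{n-1}$ is nonincreasing. For $r\ge1$ this gives $\alpha(r)\le nV(r)/r\le C$, and also
\[
r\alpha(r)\ge c\vol A(r,3r)\ge c\vol B(\gamma(2r),r)\ge cV(r)\ge cr.
\]
With $D=D(r)$, we have $B(x,D)\subseteq A(r-D,r+D)$ and $A(r,r+D)\subseteq\overline B(x,2D)$. The claim follows from these inclusions and volume doubling.
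\end{proof}

Choose a smooth precompact domain containing $o$, and let $E$ be the unbounded component of the complement of its closure. Then $M\setminus E$ is compact. Solving Dirichlet problems on an exhaustion, normalizing at one point, and applying Harnack's inequality produces a positive harmonic function $h$ on $E$ that vanishes on $\partial E$. Its flux through $\partial E$ is positive by Hopf's lemma, and we normalize the flux to be $1$. Thus
\begin{equation}\label{E:flux}
\int_E\langle\nabla h,\nabla\eta\rangle=1
\end{equation}
for every Lipschitz function $\eta$ that vanishes near $M\setminus E$ and equals $1$ near infinity.

Bounds of the following kind go back to Li and Tam \cite{lt}. We include the short proof.

\begin{lemma}\label{L:h}
The gradient of $h$ is bounded, and $c|x|\le h(x)\le C|x|$ for large $|x|$.
\end{lemma}

\begin{proof}
The Cheng--Yau estimate \cite{cy} gives $|\nabla h|\le Ch/|x|$ for large $|x|$. Integrate this along geodesics joining points of $S_r$, which have length $o(r)$, and along radial geodesics. We find that $h$ is comparable to $h_r=h(\gamma(r))$ throughout $A(r,2r)$.

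Apply \eqref{E:flux} with $\eta$ rising linearly in $|x|$ across $A(r,2r)$. This gives $1\le Ch_rV(2r)/r^2$, so $h_r\ge cr$.

Suppose that $h_{r_i}/r_i\to\infty$ along some sequence $r_i\to\infty$. For any $\varepsilon>0$ and large $i$, we then have $b\le r_i\le\varepsilon h$ on $S_{r_i}$. By the maximum principle, $b-\varepsilon h\le\max_{\partial E}|b|$ on $E\cap B(o,r_i)$. Letting $i\to\infty$ and then $\varepsilon\to0$ shows that $b$ is bounded above, which is false. Hence $h_r\le Cr$, and the gradient bound follows.
\end{proof}

We can now prove the counterpart of $\int t\,\Gamma_{\rm e}^2<\infty$. Bochner's formula takes the place of the Riccati equation. Fix an integer $j_0\ge 1$ so that $h\ge1$ and the bounds of Lemma~\ref{L:h} hold for $|x|\ge e^{j_0}$.

\begin{prop}\label{P:hardy}
We have
\[
\int_{|x|\ge e^{j_0}}|x|\,|\nabla^2h|^2<\infty.
\]
\end{prop}

\begin{proof}
As $h$ is proper, \eqref{E:flux} implies $\int_E\psi(h)|\nabla h|^2=\int\psi(t)\,dt$ for every $\psi\in C_c(0,\infty)$. Let $\chi\ge0$ be smooth and supported in $[\frac12,2T]$, with $\chi(t)=t$ on $[1,T]$ and $\int|\chi''|$ bounded independently of $T$. Since $\Ric\ge0$, we have $\Delta|\nabla h|^2\ge2|\nabla^2h|^2$. Since $h$ is harmonic, $\Delta\chi(h)=\chi''(h)|\nabla h|^2$. Therefore
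\[
2\int_E\chi(h)|\nabla^2h|^2\le\int_E\chi''(h)|\nabla h|^4\le\sup_E|\nabla h|^2\int|\chi''(t)|\,dt\le C.
\]
Now let $T\to\infty$ and use $h\ge c|x|$.
\end{proof}

\begin{coro}\label{C:J}
The function $J(r)=\int_{A(e^{j_0},r)}|\nabla^2h|$ obeys
\[
\sum_{N>j_0}\frac{J(e^N)^2}{N^2}<\infty\qquad\text{and}\qquad J(e^N)=o(\sqrt N).
\]
\end{coro}

\begin{proof}
Let $\varepsilon_j$ be the integral of $|x|\,|\nabla^2h|^2$ over $A(e^j,e^{j+1})$, so that $\sum\varepsilon_j<\infty$. By linear volume growth, the integral of $|x|^{-1}$ over this annulus is bounded. Cauchy--Schwarz then gives
\[
J(e^N)\le C\sum_{j_0\le j<N}\sqrt{\varepsilon_j}.
\]
The first claim follows from Hardy's inequality for series. The second follows by applying Cauchy--Schwarz to the tail of the sum.
\end{proof}

\section{Volumes of Balls}\label{S:3}

To convert information about $\nabla^2h$ into information about distances, we follow a scalar quantity along the flow of $\nabla h$. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $s>0$, set
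\[
m_s(x)=\int_M\zeta\bigl(d(x,y)/s\bigr)\,dy.
\]
This function is locally Lipschitz, and $\vol B(x,s)\le m_s(x)\le\vol B(x,2s)$.

We need the segment inequality of Cheeger and Colding \cite[Theorem~2.11]{cc}. Let $\gamma_{xy}$ denote the minimizing geodesic from $x$ to $y$, which is unique for almost every pair. For $B=B(z,R)$ and $f\ge0$,
\begin{equation}\label{E:segment}
\int_{B\times B}\Bigl(\int_{\gamma_{xy}}f\Bigr)\,dx\,dy\le C_nR\,\vol(B)\int_{B(z,2R)}f.
\end{equation}

\begin{lemma}\label{L:transport}
Let $U$ be a compact set whose closed $6s$-neighborhood $U'$ lies in $E$. Then
\[
\int_U\bigl|\langle\nabla h,\nabla\log m_s\rangle\bigr|\le C_n\int_{U'}|\nabla^2h|.
\]
\end{lemma}

\begin{proof}
Since $\nabla h$ is divergence free, $\int\langle\nabla h(y),\nabla_y\zeta(d(x,y)/s)\rangle\,dy=0$. Adding this to the derivative of $m_s$ gives, for almost every $x$ within $s$ of $U$,
\[
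\langle\nabla h,\nabla m_s\rangle(x)=\frac1s\int\zeta'\bigl(d(x,y)/s\bigr)
\Bigl[\langle\nabla h(x),\nabla_xd\rangle+\langle\nabla h(y),\nabla_yd\rangle\Bigr]\,dy.
\]
The bracket is the increment of $\langle\nabla h,\dot\gamma_{xy}\rangle$ along $\gamma_{xy}$. Its absolute value is therefore at most $\int_{\gamma_{xy}}|\nabla^2h|$.

Let $z\in U$. On $B(z,s)$ we have $\vol B(z,3s)\le C_nm_s$, by volume doubling. So \eqref{E:segment} with $R=3s$ yields
\[
\int_{B(z,s)}\bigl|\langle\nabla h,\nabla\log m_s\rangle\bigr|\le C_n\int_{B(z,6s)}|\nabla^2h|.
\]
Sum this over a maximal $s$-separated subset of $U$. The balls $B(z,s)$ cover $U$, and the overlap of the balls $B(z,6s)$ is bounded in terms of $n$.
\end{proof}

The next lemma expresses the fact that $M$ is at least two-dimensional at scales below the diameter of its cross-section. We use the splitting theorem for limit spaces \cite{cc,gigli} in the following form. Suppose a pointed measured Gromov--Hausdorff limit of $n$-manifolds with $\Ric\ge0$ and normalized volumes contains a line. Then it is a product $\R\times N$ in which the line is a factor, and its measure is a product $dt\times\nu$. Moreover, $(N,\nu)$ is a geodesic space satisfying the Bishop--Gromov inequality of dimension $n-1$.

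\begin{lemma}\label{L:thin}
There is a constant $C_n$ with the following property. For each $\theta\in(0,\frac14)$, all sufficiently large $r$, and all $x\in S_r$,
\[
\vol B(x,\theta D(r))\le C_n\theta^2\vol B(x,D(r)).
\]
\end{lemma}

\begin{proof}
Take any $r_i\to\infty$ and $x_i\in S_{r_i}$. Rescale $M$ so that $D(r_i)$ becomes $1$, and pass to a subsequential limit based at $x_i$. The point $\gamma(r_i)$ is within distance $1$ of $x_i$. By Lemma~\ref{L:basic}(a), $\gamma$ therefore converges to a line $\ell$, and the limit space splits as $\R\times N$.

The rescaled functions $|x|-r_i$ converge to a $1$-Lipschitz function $f$ with $f(\ell(t))=t$. Hence
\[
t-d(\cdot,\ell(t))\le f\le d(\cdot,\ell(-t))-t.
\]
Letting $t\to\infty$ shows that $f$ is the coordinate on the factor $\R$. So all limit points of $S_{r_i}$ lie in $\{0\}\times N$. In particular, $\diam N\ge1$ and $x_i\to(0,y)$ for some $y\in N$.

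Choose $y'\in N$ with $d(y,y')=\frac12$. The closed ball $\overline B(y,\theta)$ lies in the closed annulus about $y'$ with radii $\frac12\pm\theta$. Bishop--Gromov and doubling give
\[
\nu\bigl(\overline B(y,\theta)\bigr)\le C_n\theta\,\nu\bigl(B(y',1)\bigr)\le C_n\theta\,\nu\bigl(B(y,\tfrac12)\bigr).
\]
In the product, the closed $\theta$-ball about $(0,y)$ lies in $[-\theta,\theta]\times\overline B(y,\theta)$, and the open unit ball contains $(-\frac12,\frac12)\times B(y,\frac12)$. The ratio of their measures is thus at most $C_n\theta^2$. The sequence was arbitrary, so the lemma holds with twice this constant.
\end{proof}

\section{Diameter Growth: The Upper Bound}\label{S:4}

We now show that each increase of $D$ by a fixed large factor uses up a definite amount of $\int|\nabla^2h|$.

\begin{prop}\label{P:count}
For all large $r$, we have $\log_+D(r)\le C+CJ(r)$.
\end{prop}

\begin{proof}
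We may assume that $D$ is unbounded. For $\Lambda\ge2$, to be chosen shortly, let
\[
r_k=\min\{r:D(r)\ge\Lambda^k\}.
\]
By Lemma~\ref{L:basic}(b), the minimum exists, $D(r_k)=\Lambda^k$, and $r_k-r_{k-1}\ge\Lambda^k/4$.

Let $k$ be large and put $s=\Lambda^k/100$. By Lemma~\ref{L:basic}(c) and doubling,
\[
m_s\ge c_1s\quad\text{on }S_{r_k}.
\]
On the next sphere, $D(r_{k+1})=100\Lambda s$. Lemma~\ref{L:thin} with $\theta=1/(50\Lambda)$ and Lemma~\ref{L:basic}(c) give
\[
m_s\le C_1s/\Lambda\quad\text{on }S_{r_{k+1}}.
\]
The constants $c_1$ and $C_1$ do not depend on $\Lambda$ or $k$. Fix $\Lambda\ge\max\{2,eC_1/c_1\}$, and then $k_0$ so that both bounds hold for $k\ge k_0$ and $r_{k_0-1}>e^{j_0}$.

On $A(r_k,r_{k+1})$, define
\[
\eta=\min\bigl\{1,\log_+(c_1s/m_s)\bigr\}.
\]
This function vanishes on $S_{r_k}$ and equals $1$ on $S_{r_{k+1}}$. Extending it by $0$ inside and by $1$ outside gives a Lipschitz function to which \eqref{E:flux} applies. The $6s$-neighborhood of $A(r_k,r_{k+1})$ lies in $A(r_{k-1},r_{k+2})$, so Lemma~\ref{L:transport} yields
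\[
1=\int\langle\nabla h,\nabla\eta\rangle
\le\int_{A(r_k,r_{k+1})}\bigl|\langle\nabla h,\nabla\log m_s\rangle\bigr|
\le C_n\int_{A(r_{k-1},r_{k+2})}|\nabla^2h|.
\]
Summing gives $k-k_0\le3C_nJ(r_{k+2})$ for $k\ge k_0$. If $D(r)\ge\Lambda^{k+2}$, then $r\ge r_{k+2}$, and so $k\le k_0+3C_nJ(r)$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:upper}]
For $e^{N-1}\le r\le e^N$ and $N$ large, Proposition~\ref{P:count} gives $\log_+D(r)\le C+CJ(e^N)$. Both parts of \eqref{E:main} now follow from Corollary~\ref{C:J}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:type}]
A manifold with more than one end is a cylinder over a compact manifold, and there is nothing to prove. Otherwise $D(r)=o(r^{1/n})$ by Theorem~\ref{T:upper}, and the theorem of Abresch and Gromoll \cite{ag} applies. They measure diameters by paths that avoid a smaller concentric ball. This makes no difference here, because minimizing geodesics between points of $S_r$ have length $o(r)$.
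\end{proof}

\section{Diameter Growth: The Examples}\label{S:5}

We turn to the converse direction, in which the shear is prescribed. Let $g_\sigma$ be a smooth family of metrics on $\bbS^m$, all with the same volume form. The endomorphism $G=\frac12g_\sigma^{-1}\partial_\sigma g_\sigma$ is then trace free. Given functions $\rho(r)>0$ and $\sigma(r)$, consider
\begin{equation}\label{E:ansatz}
g=dr^2+\rho(r)^2g_{\sigma(r)}.
\end{equation}

\begin{lemma}\label{L:ricci}
Let $X$ be a unit vector for $g_\sigma$. The Ricci curvature of \eqref{E:ansatz} is given by
\begin{align}
\Ric(\partial_r,\partial_r)&=-m\rho''/\rho-\sigma'^2|G|^2,\label{E:rad}\\
\Ric(\partial_r,X/\rho)&=\sigma'\rho^{-1}(\dv G)(X),\label{E:mix}
\end{align}
where the divergence is that of $g_\sigma$. As an endomorphism of $T\bbS^m$, its tangential part is
\begin{equation}\label{E:tan}
\frac{\Ric_{g_\sigma}-(m-1)\rho'^2-\rho\rho''}{\rho^2}
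-\Bigl(\sigma''+\frac{m\sigma'\rho'}{\rho}\Bigr)G-\sigma'^2\partial_\sigma G.
\end{equation}
\end{lemma}

\begin{proof}
The level sets of $r$ have shape operator $S=\rho'/\rho+\sigma'G$. By the Riccati, Codazzi, and Gauss equations, the three parts of the Ricci tensor are
\[
-\tr S'-|S|^2,\qquad \dv S-d\tr S,\qquad \rho^{-2}\Ric_{g_\sigma}-S'-(\tr S)S.
\]
Substitute $S$ and use $\tr G=0$.
\end{proof}

To exploit \eqref{E:rad} fully, we need a family that stretches the sphere indefinitely while keeping the mixed term \eqref{E:mix} under uniform control. On $\bbS^2$, with height $x\in[-1,1]$ and longitude $\vartheta$, define for $\sigma\ge0$
\[
g_\sigma=\frac{dx^2}{f}+f\,d\vartheta^2,\qquad f=\frac{2(1-x^2)}{1+w},\qquad w=\sqrt{x^2+e^\sigma(1-x^2)}.
\]
All these metrics have area form $dx\,d\vartheta$, and $g_0$ is round. They are smooth at the poles, jointly in $\sigma$. Indeed, $g_\sigma-g_0$ is a combination, with smooth coefficients, of the squares of the smooth forms $dx$ and $(1-x^2)\,d\vartheta$.

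\begin{lemma}\label{L:family}
The Gauss curvature $K$ of $g_\sigma$ satisfies $K\ge e^{-\sigma/2}$. Moreover,
\[
|G|^2\le\tfrac18,\qquad|\partial_\sigma G|\le1,\qquad|\dv G|^2\le\tfrac14K,\qquad f\le2e^{-\sigma/2}.
\]
\end{lemma}

\begin{proof}
We use repeatedly that $1\le w\le e^{\sigma/2}$ and $e^\sigma(1-x^2)\le w^2$. These give the bound on $f$ at once. Differentiating $f=2(w-1)/(e^\sigma-1)$ gives
\[
f_x=-\frac{2x}{w},\qquad K=-\tfrac12f_{xx}=\frac{e^\sigma}{w^3}\ge e^{-\sigma/2}.
\]

Both $w_\sigma=e^\sigma(1-x^2)/(2w)$ and $w_{\sigma\sigma}=w_\sigma-w_\sigma^2/w$ lie in $[0,w/2]$. Hence $\psi=f_\sigma/f=-w_\sigma/(1+w)$ satisfies $|\psi|\le\frac12$ and $|\psi_\sigma|\le\frac12$. In the coordinates $(x,\vartheta)$, $G$ is diagonal with entries $\mp\psi/2$. This gives the first two bounds.

Finally, $\dv G$ has only a meridional component, equal to $-f_{x\sigma}/(2\sqrt f)$. As $f_{x\sigma}=2xw_\sigma/w^2$,
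\[
|\dv G|^2=\frac{x^2w_\sigma^2}{w^4f}\le\frac{e^{2\sigma}(1-x^2)}{4w^5}\le\frac{e^\sigma}{4w^3}=\frac K4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
Adding $\log(1+s)$ to $\phi$, we may assume that $\phi\to\infty$. By concavity, $0\le\phi'(s)\le\phi(s)/s$. So $\phi'$ is square integrable at infinity and decreases to $0$.

We first choose the shear. Let $R$ be large, and let $\Sigma$ be the convolution of $8\,[\phi-\phi(\log R)]_+$ with a fixed nonnegative mollifier supported in $[0,1]$. Then $\Sigma$ is nondecreasing and vanishes for $s\le\log R$. The norms $\|\Sigma'\|_2$, $\|\Sigma'\|_\infty$, and $\|\Sigma''\|_\infty$ tend to $0$ as $R\to\infty$. Put
\[
\sigma(r)=\Sigma(\log r),\qquad P(r)=\sigma'(r)^2+r^{-3}.
\]
For large $R$ and $r\ge R$ we have
\[
\sigma\le\log r,\qquad|\sigma'|\le\frac1r,\qquad|\sigma''|\le\frac2{r^2},\qquad\int_{R/2}^\infty tP(t)\,dt\le\tfrac1{10}.
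\]

Next we solve for the area. Iteration gives a solution of
\[
\rho(r)=1-\int_r^\infty(t-r)P(t)\rho(t)\,dt,\qquad r\ge R/2.
\]
It obeys $\rho''=-P\rho$, $\frac9{10}\le\rho\le1$, and $0<\rho'\le1/(10r)$. Since $\rho'(R)<\rho(R)/R<1$, we can extend $\rho$ smoothly from $[R,\infty)$ to $[0,\infty)$ so that $\rho''<0$ for $r>0$ and $\rho=\sin r$ near $0$.

Now \eqref{E:ansatz} is a complete smooth metric on $\R^3$, and $r$ is the distance from the origin. The spheres have area at most $4\pi$, so the volume growth is linear.

For $r\le R$, the cross-sections are round, $\rho''<0$, and $0<\rho'<1$, so the curvature is positive. For $r\ge R$ we use Lemmas~\ref{L:ricci} and~\ref{L:family}. The tangential part is at least $K/\rho^2-C/r^2$, with an absolute constant $C$. As $K\ge r^{-1/2}$, this exceeds $K/(2\rho^2)$ when $R$ is large. The radial part is at least $2P-\sigma'^2/8>\sigma'^2$. The square of the mixed part is at most $\sigma'^2K/(4\rho^2)$, which is smaller than the product of the other two. Hence $\Ric>0$.

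It remains to estimate the distance between the poles of $S_r$, for $r\ge2R$. A path joining them that enters $B(o,r/2)$ has length at least $r$. Any other such path has length at least
\[
\int\rho f^{-1/2}|dx|\ge e^{\sigma(r/2)/4}.
\]
As $\phi'$ is bounded at infinity, $\sigma(r/2)/4\ge2\phi(\log r)-C$. Since $\phi\to\infty$ and $\phi(s)=o(s)$, we conclude that $\log D(r)\ge\phi(\log r)$ for large $r$.
\end{proof}

\section{A Busemann Function That Is Not Proper}\label{S:6}

This section proves Theorem~\ref{T:bus}. We first use shear to stretch the cross-section of a conical end until the cone nearly contains a line. At a much larger scale, we then close off one half of this line. This leaves $o$ partway up a long tube, and points at the closed end of the tube are much farther from infinity than $o$ is. The two steps are repeated infinitely often.

Let $m=n-1\ge2$. We say that a manifold \emph{ends in the cone over} $(\bbS^m,g)$ if, outside a compact set, it is isometric to a region $\{r>r_0\}$ of the metric $dr^2+r^2g$.

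\begin{lemma}\label{L:link}
Let $g_s$, $0\le s\le1$, be a smooth family of metrics on $\bbS^m$ with $\Ric_{g_s}>m-1$. Suppose that $\vol g_1\le\vol g_s$ for all $s$, with strict inequality at $s=0$. If $M$ has $\Ric\ge0$ and ends in the cone over $g_0$, then its metric can be changed, outside any given compact set, to one that has $\Ric\ge0$ and ends in the cone over $g_1$.
\end{lemma}

\begin{proof}
First let $\hat g_s$ be a family with $\Ric>m-1$ and a common volume form, and let $\lambda\in(0,1)$. We show how to pass from the cone over $\hat g_0$ to the cone over $\lambda^2\hat g_1$.

Let $\kappa$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\kappa'\ge1$ on $[\frac13,\frac23]$. Use \eqref{E:ansatz} with
\[
\sigma(r)=\kappa\Bigl(\frac{3\log r}{T}-1\Bigr),\qquad
\rho'(r)=1-(1-\lambda)\,\kappa\Bigl(\frac{\log r}{T}\Bigr),\qquad\rho(0)=0.
\]
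Then $\rho$ is concave and $\lambda r\le\rho\le r$. Off the support of $\sigma'$, Lemma~\ref{L:ricci} gives $\Ric\ge0$ directly. On the support of $\sigma'$, for large $T$, it bounds the radial, tangential, and mixed parts by
\[
\ge\frac{c}{Tr^2}-\frac{C}{T^2r^2},\qquad\ge\frac{c}{r^2}-\frac{C}{Tr^2},\qquad O\Bigl(\frac1{Tr^2}\Bigr),
\]
respectively. Here the constants do not depend on $T$. So $\Ric>0$ there once $T$ is large. The metric is the cone over $\hat g_0$ for $r\le1$, and the cone over $\lambda^2\hat g_1$ for $r\ge e^T$. By dilation, the transition can be placed as far out as we wish.

For the given family, choose $c_s\le1$ so that $c_sg_s$ has the same volume as $g_1$. Then $c_0<1$ and $c_1=1$. For $\lambda<1$ close to $1$, the metrics $\lambda^{-2}c_sg_s$ have $\Ric>m-1$, and $\lambda^{-2}c_0<1$. By Moser's theorem \cite{moser}, we may pull them back by diffeomorphisms so that they have a common volume form. Apply the construction once with a constant family, to pass from $g_0$ to $\lambda^{-2}c_0g_0$. Apply it again to pass from $\lambda^{-2}c_0g_0$ to $g_1$.
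\end{proof}

The closing-off is done with a convex hypersurface. Write points of $\R^{n+1}$ as $(x_0,x_1,x')$ with $x'\in\R^{n-1}$, and let
\[
\mathcal C=\{x_0\ge|(x_1,x')|\}.
\]
We call an invertible linear image of $\mathcal C$, or a translate of such an image, an \emph{elliptic cone}. Its boundary is the metric cone over its link. The link is a strictly convex hypersurface of $\bbS^n$, and so has $\Ric>m-1$ by the Gauss equation. Any two such links are joined by a smooth family of them, because $GL^+(n+1,\R)$ is connected.

\begin{lemma}\label{L:cap}
There are $a,\delta>0$ with the following property. For $0<\varepsilon\le a$, let $L_\varepsilon(x_0,x_1,x')=(ax_0,x_1,\varepsilon x')$. Then there is a complete convex hypersurface $X\subset\R^{n+1}$, smooth except at $0$, such that:

{\rm(a)} $X$ agrees with $\partial(L_\varepsilon\mathcal C)$ near $0$, and with the boundary of another elliptic cone outside a compact set. The region between a link of the first cone and a link of the second is diffeomorphic to $[0,1]\times\bbS^m$.

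{\rm(b)} The set $\Omega=X\cap\{x_1\le1\}$ is compact and contains a point $p$ with $x_1(p)=-\delta$.

{\rm(c)} Every point of $\partial\Omega$ is joined to $0$ by a path in $\Omega$ of length at most $1+\delta/2$.
\end{lemma}

\begin{proof}
Let $\xi=(2,1,0)$. Let $\mathcal C'$ be a round cone with vertex $-\xi$ and axis direction $\xi$, so narrow that all its directions lie in the interior of $\mathcal C\cap\{x_1>0\}$. Then $0$ is interior to $\mathcal C'$, the vertex $-\xi$ is not in $\mathcal C$, and $\mathcal C'$ lies in the interior of $\mathcal C$ outside a compact set.

Round off the compact edge of $\mathcal C\cap\mathcal C'$ by taking a regularized maximum of convex defining functions of the two cones. This gives a convex set $\mathcal K$ that agrees with $\mathcal C$ near $0$ and with $\mathcal C'$ outside a compact set, and whose boundary is smooth except at $0$. We take $X=\partial(L_\varepsilon\mathcal K)$.

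Projection along $\xi$ identifies $\partial\mathcal K$ with $\R^n$, and it sends the generators of both cones to rays from the origin. This gives (a).

The function $x_1$ is proper and bounded below on $\mathcal K$. It takes a negative value $-\delta$ at some point of $\partial\mathcal C\cap\partial\mathcal K$ near $0$. This gives (b).

The lower boundary of the planar convex set $\mathcal K\cap\{x'=0\}$ contains a graph over $0\le x_1\le1$ that starts at $0$. Its image under $L_\varepsilon$ joins $0$ to $\partial\Omega$ and has length at most $1+Ca$. The intrinsic diameter of $\partial\Omega$ is at most $Ca$. Here $C$ depends only on $\mathcal K$, so (c) holds for small $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bus}]
We construct complete manifolds $M_j$ with $\Ric\ge0$, each ending in the boundary of an elliptic cone, such that $M_{j+1}$ agrees with $M_j$ on a ball $B(o,R_j)$. Let $M_1$ be the boundary of a round cone with its tip rounded off convexly. Write $\theta_j>0$ for the limit of $V(r)/r^n$ in $M_j$; it depends only on the final link. By Bishop--Gromov, $V(r)\ge\theta_jr^n$ in $M_j$ for all $r$.

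Suppose $M_j$ is given. Join its final link to the link of $L_a\mathcal C$ through links of elliptic cones. Then continue through the links of $L_\varepsilon\mathcal C$, with $\varepsilon$ decreasing from $a$. The volume of these links tends to $0$ with $\varepsilon$. Indeed, each is the radial projection of an ellipsoid in $\{x_0=1\}$ with $n-1\ge2$ shrinking axes and one fixed axis. We may therefore stop at a value of $\varepsilon$ for which the volume is smaller than at all earlier stages of the path.

This choice fixes the hypersurface $X$ of Lemma~\ref{L:cap}. Let $\theta_{j+1}$ be its asymptotic volume ratio. Now choose $R_j\ge j$ so large that $\omega(r)\ge1/\theta_{j+1}$ for $r\ge R_j$. For $j\ge2$, require also that $R_j>R_{j-1}$ and that $B(o,R_j)$ contains the set $\Omega_{j-1}$ defined at the previous step.

By Lemma~\ref{L:link}, we can alter $M_j$ outside $B(o,R_j)$ so that it ends in the cone $\partial(L_\varepsilon\mathcal C)$. Fix a compact core of this manifold that contains $B(o,R_j)$ and is bounded by a link of the cone. For large $T$, the dilate $TX$ agrees with the same cone far beyond this link. Remove the tip of $TX$ and insert the core. The result, $M_{j+1}$, is smooth and has $\Ric\ge0$, since convex hypersurfaces have nonnegative curvature.

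Let $\Omega_j$ be the compact part of $M_{j+1}$ bounded by $T\partial\Omega$, and let $p_j=Tp$. Write $d_j$ for the path metric of $\Omega_j$. Off the core, $x_1$ is $1$-Lipschitz, and on the boundary of the core it is bounded independently of $T$. So Lemma~\ref{L:cap} gives, for every $z\in\partial\Omega_j$,
\[
d_j(p_j,z)\ge(1+\delta)T-C_j,\qquad d_j(o,z)\le(1+\delta/2)T+C_j,
\]
where $C_j$ is independent of $T$. Fix $T$ so large that
\begin{equation}\label{E:gap}
d_j(o,z)-d_j(p_j,z)\le-j\qquad\text{for all }z\in\partial\Omega_j.
\end{equation}
This completes the inductive step.

Let $M$ be the limit manifold, which agrees with $M_j$ on $B(o,R_j)$ for every $j$. It is complete and has $\Ric\ge0$. It is obtained from a closed ball by attaching infinitely many collars $[0,1]\times\bbS^m$, and so is diffeomorphic to $\R^n$. For $R_j\le r\le R_{j+1}$, the ball $B(o,r)$ is the same as in $M_{j+1}$. Thus $V(r)\ge\theta_{j+1}r^n\ge r^n/\omega(r)$.

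Let $y\in M\setminus\Omega_j$, and let $z$ be the first point at which a minimizing geodesic from $p_j$ to $y$ meets $\partial\Omega_j$. Then
\[
d(p_j,y)=d_j(p_j,z)+d(z,y),\qquad|y|\le d_j(o,z)+d(z,y).
\]
By \eqref{E:gap}, $|y|-d(p_j,y)\le-j$. Taking $y\in S_R$ nearest to $p_j$ and letting $R\to\infty$ gives $b_o(p_j)\le-j$.

Finally, $b_o$ is $1$-Lipschitz and vanishes at $o$, so $p_j$ tends to infinity. Also, $b_o\to+\infty$ along any ray from $o$. Since $\R^n$ has one end, $p_j$ can be joined to such a ray outside any given compact set once $j$ is large. Hence $\{b_o=0\}$ is unbounded.
\end{proof}

\end{document}
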